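# Neumann's conjecture on the $\bar\mu$-invariant: a counterexample, and the definite case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neumann conjectured in 1980 that the Neumann–Siebenmann invariant $\bar\mu$ of plumbed homology spheres is a homology cobordism invariant. We disprove this: an explicit plumbing tree with $b^+=1$ has $\bar\mu=2$, and its boundary bounds a smooth integral homology ball. In contrast, we prove that $\bar\mu$ vanishes on every *negative definite* plumbed homology sphere of finite order in the homology cobordism group. That proof uses Némethi's sublevel sets of the Riemann–Roch function and a new vanishing theorem for their homology.

## 1. Introduction

All manifolds are smooth and oriented. Let $\Gamma$ be a weighted tree or forest with vertex set $V$. Let $P(\Gamma)$ be the associated plumbing of disc bundles over spheres, and put $Y=Y(\Gamma)=\partial P(\Gamma)$. The lattice $\Lambda=H_2(P(\Gamma);\mathbb Z)$ has a basis $\{b_v\}_{v\in V}$. For $J\subseteq V$ write $b_J=\sum_{v\in J}b_v$. We assume that the intersection form is nondegenerate, so $Y$ is a rational homology sphere.

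A subset $W\subseteq V$ is a *Wu set* if $w=b_W$ is characteristic, that is, $w\cdot x\equiv x\cdot x \pmod 2$ for all $x\in\Lambda$. Wu sets correspond bijectively to spin structures $\mathfrak s$ on $Y$. As a spin$^c$ structure, $\mathfrak s$ is the restriction of the one on $P(\Gamma)$ with first Chern class dual to $w$. The Neumann–Siebenmann invariant [Ne, Si] is
$$\bar\mu(Y,\mathfrak s)=\tfrac18\big(\sigma(P(\Gamma))-w\cdot w\big).$$
It is independent of the plumbing, is additive under connected sum, and changes sign with the orientation. For integral homology spheres it is an integer lift of the Rokhlin invariant.

**Conjecture** (Neumann [Ne]). *$\bar\mu$ is a homology cobordism invariant of plumbed homology spheres. In particular, it vanishes on those that bound homology balls.*

### Previous results

- Saveliev [Sa1, Theorem 1] proved the inequality $\bar\mu(Y)\ge0$ when $\Gamma$ is negative definite and $Y$ bounds a homology ball.
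- Fukumoto, Furuta and Ue [FF, FFU] and Saveliev [Sa2] used the orbifold $10/8$-inequality to treat Seifert homology spheres and some further classes of plumbings. Ue [U] treated Seifert rational homology spheres, and Stipsicz [St] treated links of rational singularities.
- Dai [D] and Dai–Manolescu [DM] proved the conjecture for the almost rational graphs introduced by Némethi [N1].
- Dai–Stoffregen [DS, Corollary 1.3] proved it for all connected sums of almost rational homology spheres, with arbitrary orientations.

To my knowledge, the general conjecture has remained open, as has its vanishing statement for general negative definite graphs.

### New results

Let $\Gamma_1$ be the following tree with 19 vertices.

```
  -2   -3     -2   -3     -2   -3
    \  /        \  /        \  /
     -1          -1          -1
      |           |           |
      +-------- -11 ----------+
                  |
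          -2 --- -1
                  |
                 -3
                  |
          -2 --- -2 --- -2 --- -2 --- -2 --- -2
```

**Theorem A.** *Neumann's conjecture is false.*

1. *The plumbing $P(\Gamma_1)$ has $b^+=1$. Its boundary is an irreducible integral homology sphere with $\bar\mu=2$ that bounds an integral homology ball.*
2. *Every even integer is the $\bar\mu$-invariant of an irreducible plumbed homology sphere that bounds an integral homology ball.*

By taking connected sums, it follows that a function of $\bar\mu$ is a homology cobordism invariant of all plumbed homology spheres only if it is a function of the Rokhlin invariant.

No such example has $b^+=0$. Let $d$ be the Ozsváth–Szabó correction term, and let $\underline d\le d\le\bar d$ be the involutive correction terms of Hendricks–Manolescu [HM].

**Theorem B.** *Let $\Gamma$ be any negative definite tree, and let $\mathfrak s$ be a spin structure on $Y=Y(\Gamma)$. Then*
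$$-2\bar\mu(Y,\mathfrak s)\ \le\ \underline d(Y,\mathfrak s)\ \le\ d(Y,\mathfrak s)\ =\ \bar d(Y,\mathfrak s).$$
*Moreover, $\underline d(Y,\mathfrak s)=d(Y,\mathfrak s)$ if and only if $d(Y,\mathfrak s)=-2\bar\mu(Y,\mathfrak s)$.*

**Corollary C.** *Let $\Gamma$ be a negative definite forest. If $(Y(\Gamma),\mathfrak s)$ bounds a spin rational homology ball, then $\bar\mu(Y(\Gamma),\mathfrak s)=0$.*

*Consequently, a homology sphere that is the link of a normal surface singularity has infinite order in the homology cobordism group whenever $\bar\mu\neq0$. In particular, this holds whenever its Rokhlin invariant is one.*

Two questions are not decided here. One is whether a counterexample can bound a contractible manifold. The other is whether two negative definite plumbed homology spheres in the same *nonzero* cobordism class can have different $\bar\mu$.

### Method

Némethi's idea in [N1] is to filter $\Lambda$ by the sublevel sets of the Riemann–Roch function $\chi$, and to control these sets by Laufer's computation sequences. Their components form the *graded root*, which computes Heegaard Floer homology for almost rational graphs.

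We show that for an arbitrary negative definite tree, the lowest vertices of the graded root still give a basis of the top degree of $HF^-$. We also show that the corresponding components are acyclic. Now $d$ measures the minimum of $\chi$, while $\bar\mu$ measures $\chi$ on the cube at its centre of symmetry. A symmetric acyclic component must contain that cube. This proves Theorem B.

The same comparison of centre and minimum suggests where to look for a counterexample. For odd $p>0$, the $p$-surgery on a sum of $r$ right-handed trefoils bounds a plumbing with $b^+=1$ and has $d+2\bar\mu=2\lfloor r/2\rfloor$. This points to rational plane curves with several cusps. The proof of Theorem A is elementary and does not depend on this motivation, so we give it first.

## 2. The counterexample

We use the operation of cutting a cycle in a configuration of curves, due to tom Dieck and Petrie [tDP] in the theory of homology planes (see also [P]). No novelty is claimed for the resulting algebraic surface.

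### 2.1. The tricuspidal quartic and its bitangent

Let $C\subset\mathbb{CP}^2$ be the image of the map
$$t\longmapsto[\,2t^3+1:\ t^4+2t:\ t^2\,],\qquad t\in\mathbb{CP}^1 .$$
In affine coordinates it is $x=2t+t^{-2}$, $y=t^2+2t^{-1}$. We have $x'=2(1-t^{-3})$ and $y'=tx'$. Thus $t$ is the slope of the tangent line, so the map is birational onto its image. Hence $C$ is a rational quartic.

The derivative vanishes at the three cube roots of unity, whose images $(3t,3t^2)$ are distinct. The $\delta$-invariants of a rational quartic sum to $3$. So these three points are ordinary cusps, and $C$ has no other singular point.

Let $L$ be the line at infinity. It meets $C$ at the smooth points $t=0$ and $t=\infty$, each with intersection multiplicity $2$.

### 2.2. Eighteen blow-ups

We keep the same name for a curve and its proper transforms. Let $h$ be the class of a line. Greek letters denote the total transforms of exceptional curves.

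1. At the $i$-th cusp ($i=1,2,3$), make the three blow-ups of the standard embedded resolution. Call the exceptional curves $A_i,B_i,N_i$, in order, with total classes $\alpha_i,\beta_i,\gamma_i$. Afterwards $N_i$ meets $A_i$, $B_i$ and $C$ transversally at three distinct points.
2. At the $j$-th tangency of $C$ and $L$ ($j=1,2$), blow up twice to separate them. Call the exceptional curves $F_j,G_j$, with total classes $\varphi_j,\psi_j$. Afterwards $G_j$ meets $F_j$, $C$ and $L$ transversally at three distinct points.
3. Blow up $C\cap G_2$ to obtain $H_1$. Then, for $k=1,\dots,4$, blow up $C\cap H_k$ to obtain $H_{k+1}$. The total classes are $\eta_1,\dots,\eta_5$.

The resulting surface is $X=\mathbb{CP}^2\#18\overline{\mathbb{CP}}{}^2$. All the named curves are smooth spheres, and they cross normally. Their dual graph has exactly one cycle, namely
$$C,\ G_1,\ L,\ G_2,\ H_1,\ \dots,\ H_5,\ C.$$
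Let $\Delta$ be the union of all these curves **except $H_5$**. Its 19 components are listed below.

| Curve | Class | Square | Neighbours in $\Delta$ |
|---|---|---|---|
| $C$ | $4h-\sum_i(2\alpha_i+\beta_i+\gamma_i)-\sum_j(\varphi_j+\psi_j)-\sum_{k=1}^5\eta_k$ | $-11$ | $N_1,N_2,N_3,G_1$ |
| $L$ | $h-\sum_j(\varphi_j+\psi_j)$ | $-3$ | $G_1,G_2$ |
| $A_i$ | $\alpha_i-\beta_i-\gamma_i$ | $-3$ | $N_i$ |
| $B_i$ | $\beta_i-\gamma_i$ | $-2$ | $N_i$ |
| $N_i$ | $\gamma_i$ | $-1$ | $A_i,B_i,C$ |
| $F_j$ | $\varphi_j-\psi_j$ | $-2$ | $G_j$ |
| $G_1$ | $\psi_1$ | $-1$ | $C,F_1,L$ |
| $G_2$ | $\psi_2-\eta_1$ | $-2$ | $L,F_2,H_1$ |
| $H_k$, $k\le4$ | $\eta_k-\eta_{k+1}$ | $-2$ | along the chain $G_2,H_1,\dots,H_4$ |

The dual graph of $\Delta$ is $\Gamma_1$. So a closed regular neighbourhood $P$ of $\Delta$ is $P(\Gamma_1)$. Put $Y_1=\partial P$.

### 2.3. The complement is a homology ball

**Lemma 2.1.** *The map $H_2(P;\mathbb Z)\to H_2(X;\mathbb Z)$ is an isomorphism.*

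*Proof.* Both groups are free of rank 19, so it suffices to show that the cokernel is zero. We read off relations in the cokernel from the table.

The curves $N_i,B_i,A_i$ give $\gamma_i=\beta_i=\alpha_i=0$. The curves $G_1,F_1$ give $\psi_1=\varphi_1=0$. The curves $F_2,G_2,H_1,\dots,H_4$ give
$$\varphi_2=\psi_2=\eta_1=\dots=\eta_5=:\eta .$$
Finally, $L$ gives $h=2\eta$ and $C$ gives $4h=7\eta$. Hence $\eta=0$ and $h=0$. ∎

So the form of $P$ is unimodular, with $b^+=1$ and $\sigma=-17$. In particular $Y_1$ is an integral homology sphere.

Let $Z=X\setminus\operatorname{int}P$. It is connected, since $X$ and $Y_1$ are. Mayer–Vietoris gives
$$H_i(P)\oplus H_i(Z)\cong H_i(X)\qquad(i=1,2).$$
By Lemma 2.1, $H_1(Z)=H_2(Z)=0$. Also $H_3(Z)\cong H^1(Z,\partial Z)$ injects into $H^1(Z)=0$. Therefore $-Z$ is an integral homology ball with boundary $Y_1$.

### 2.4. The invariant

Take
$$W=\{C,\ L,\ F_1,\ F_2,\ A_1,A_2,A_3,\ B_1,B_2,B_3\}.$$
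Adding the classes in the table gives
$$w=5h-\sum_{i=1}^3(\alpha_i+\beta_i+3\gamma_i)-\sum_{j=1}^2(\varphi_j+3\psi_j)-\sum_{k=1}^5\eta_k .$$
All 19 coefficients are odd, so $w$ is characteristic and $W$ is the Wu set. We get $w\cdot w=25-33-20-5=-33$. As a check, the ten curves in $W$ are disjoint and their squares add up to $-33$. Hence
$$\bar\mu(Y_1)=\frac{-17+33}{8}=2 .$$

### 2.5. Irreducibility

Call a vertex of valency at least three a *node*. Cut $Y_1$ along one torus for each chain or edge joining two nodes. This gives one Seifert piece with nonempty boundary for each node. Its base is planar, and each chain running from the node to a leaf contributes a cone point, of order the absolute value of the determinant of that chain.

The bases are:

- a disc with cone points of orders $2,3$ at each $N_i$;
- a disc with cone points of orders $2,5$ at $G_2$;
- an annulus with a cone point of order $2$ at $G_1$;
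- a four-holed sphere at $C$.

Each has negative orbifold Euler characteristic. So every piece is irreducible with incompressible boundary, and $Y_1$ is irreducible. This proves Theorem A(1).

### 2.6. All even values

Let $r\ge2$. Take $r$ copies of $\Gamma_1$ and two new vertices $u,z$ of weight $0$. Join $u$ to $z$ and to the vertex $C$ of each copy. Call this tree $\Gamma_r'$.

In its surgery diagram, $z$ is a $0$-framed meridian of $u$, so this pair cancels. Thus $Y(\Gamma_r')=\#^rY_1$, which bounds a homology ball. The intersection form is the sum of a hyperbolic plane and $r$ copies of the form of $\Gamma_1$.

Now attach two arms to $z$. The first is a $(-1)$-vertex adjacent to $z$, carrying two leaves of weights $-2,-3$. The second is a $(+1)$-vertex adjacent to $z$, carrying two leaves of weights $2,3$. Call the result $\Gamma_r$.

Blowing down the first arm reverses the resolution of a cusp. It ties a local trefoil in $z$ and raises its framing by $6$. Blowing down the second ties in the mirror trefoil and lowers the framing by $6$. So $Y(\Gamma_r)$ is obtained from the diagram of $\Gamma_r'$ by tying a square knot in $z$, and $\sigma(P(\Gamma_r))=-17r$.

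The square knot is slice, and surgeries on concordant links with equal framings are homology cobordant (cf. [G]). Hence $Y(\Gamma_r)$ is a homology sphere bounding a homology ball.

The Wu set of $\Gamma_r$ consists of the $r$ copies of $W$ together with

- the two new leaves of weights $\pm3$, if $r$ is even;
- the vertex $z$ and all four new leaves, if $r$ is odd.

The parity conditions are immediate at the eight new vertices. They are unchanged at the old vertices, because $u$ is not in the set. The added vertices are nonadjacent to the other members of the set and have total weight zero. So $w\cdot w=-33r$ and $\bar\mu(Y(\Gamma_r))=2r$.

The argument of §2.5 shows that $Y(\Gamma_r)$ is irreducible. Indeed, the bases at $u$, $z$ and the copies of $C$ are spheres with at least three holes, and the two new arms give discs with two cone points. Reversing orientation gives the negative even values, and $S^3$ gives zero. This proves Theorem A(2). ∎

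## 3. A vanishing theorem for sublevel sets

From now on $\Gamma$ is a negative definite tree with $n$ vertices, and homology has coefficients in $\mathbb F=\mathbb Z/2$. Fix a characteristic element $k$ of the dual lattice of $\Lambda$, viewed inside $\Lambda\otimes\mathbb Q$. Following [N1], put
$$\chi(x)=-\tfrac12(k\cdot x+x\cdot x)\in\mathbb Z\quad(x\in\Lambda),\qquad m=\min_{\Lambda}\chi .$$
Note that
$$(k+2x)^2=k^2-8\chi(x).\tag{1}$$

For $x\in\Lambda$ and $I\subseteq V$, let $(x,I)$ be the cube in $\Lambda\otimes\mathbb R$ with vertices $x+b_J$, $J\subseteq I$. Let $S_N$ be the union of the cubes all of whose vertices satisfy $\chi\le N$. It is a finite cubical complex, empty for $N<m$. Its components are the vertices of height $N$ in the graded root of [N1]. The groups $H_q(S_N)$ make up lattice homology [N2].

**Theorem 3.1.** *$H_q(S_N)=0$ for $q>N-m$. In particular, every component of $S_m$ is $\mathbb F$-acyclic.*

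We first prove a local statement. Let $T$ be a finite forest, $a$ an integer-valued function on its vertices, and $r\in\mathbb Z$. For a set $J$ of vertices put
$$g(J)=\sum_{v\in J}a_v-e(J),$$
where $e(J)$ is the number of edges with both ends in $J$.

Call $I$ *admissible* if $g(J)\le r$ for every $J\subseteq I$, including $J=\emptyset$. Let $K(T,a,r)$ be the chain complex over $\mathbb F$ with basis the admissible sets, where $I$ has degree $|I|$ and
$$\partial I=\sum_{v\in I}(I\setminus v).$$
It is zero if $r<0$.

**Lemma 3.2.** *$H_q(K(T,a,r))=0$ for $q>r$.*

*Proof.* We induct on the number of vertices, for all $a$ and $r$ at once. If $T$ is empty, the complex is $\mathbb F$ in degree $0$ when $r\ge0$, and is zero otherwise. So the claim holds.

*Case 1: $a_v\le0$ for some $v$.* Then $g(J\cup v)\le g(J)$ for all $J$. So $I\cup v$ is admissible whenever $I$ is. The map sending $I$ to $I\cup v$ if $v\notin I$, and to $0$ otherwise, is a contracting homotopy. All homology vanishes.

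*Case 2: $a_v\ge1$ for all $v$.* Choose a vertex $v$ of valency at most one, and let $T'=T\setminus v$. Define $a'$ on $T'$ by lowering $a$ by $1$ at the neighbour of $v$, if there is one. Let $g'$ be the associated function. For $J\subseteq T'$,
$$g(J\cup v)=g'(J)+a_v,\qquad g(J)\le g'(J)+1\le g'(J)+a_v .$$
So for $I\subseteq T'$, the set $I\cup v$ is admissible exactly when $g'(J)\le r-a_v$ for all $J\subseteq I$. Separating the sets that do not contain $v$ gives a short exact sequence of complexes
$$0\to K_*(T',a,r)\to K_*(T,a,r)\to K_{*-1}(T',a',r-a_v)\to0 .$$
If $q>r$, then $q-1>r-a_v$. By induction, both outer complexes have zero homology in degree $q$, and hence so does the middle one. ∎

Case 1 is the Laufer step in [N1, Theorem 6.1(b) and Lemma 7.4], applied to whole cubes. When $a\equiv1$, the admissible sets are those of independence number at most $r$, and such complexes were studied by Kim and Lew [KL].

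*Proof of Theorem 3.1.* The cellular differential of $S_N$ is
$$\partial(x,I)=\sum_{v\in I}\big[(x,I\setminus v)+(x+b_v,I\setminus v)\big].$$
Filter the chain complex by the sum of the coordinates of $x$. This is a finite filtration, and only the terms $(x,I\setminus v)$ survive in the associated graded complex. That complex therefore splits as a direct sum over the lattice points $x$ of $S_N$.

Put $a_v(x)=\chi(x+b_v)-\chi(x)$. Since $\chi(y+y')=\chi(y)+\chi(y')-y\cdot y'$, we have
$$\chi(x+b_J)-\chi(x)=\sum_{v\in J}a_v(x)-e(J).$$
So the summand at $x$ is $K(\Gamma,a(x),N-\chi(x))$. As $N-\chi(x)\le N-m$, Lemma 3.2 shows that it has no homology in degrees $q>N-m$. The same then holds for $S_N$. ∎

## 4. The top degree of Heegaard Floer homology

Let $\mathfrak s$ be the spin$^c$ structure on $Y=Y(\Gamma)$ induced by $k$. Normalize $HF^-(S^3)=\mathbb F[U]$ so that $1$ has degree $0$. Then $d(Y,\mathfrak s)$ is the largest degree of a homogeneous element of $HF^-(Y,\mathfrak s)$ that is not $U$-torsion.

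Regard $P(\Gamma)$ minus a ball as a cobordism from $S^3$ to $Y$. Its spin$^c$ structures extending $\mathfrak s$ have Chern classes $k+2x$, with $x\in\Lambda$. Let
$$\theta(x)\in HF^-(Y,\mathfrak s)$$
be the image of $1$ under the corresponding cobordism map. Put $c=(k^2+n)/4$.

We use four known facts. None of them restricts the number of bad vertices of $\Gamma$.

**(F1)** The class $\theta(x)$ is not $U$-torsion, and its degree is $((k+2x)^2+n)/4=c-2\chi(x)$. This is the grading formula, together with the fact that a negative definite cobordism with $b_1=0$ between rational homology spheres induces an isomorphism on $HF^\infty$ [OS1, §9].

**(F2)** If $\chi(x)=\chi(x+b_v)$, then $\theta(x)=\theta(x+b_v)$. This is the adjunction relation for the sphere $b_v$. It is stated in [OS2, §2] for the dual maps on $HF^+(-Y)$.

**(F3)** Suppose $\mathfrak s$ is self-conjugate, and let $\iota_*$ be the conjugation involution of $HF^-(Y,\mathfrak s)$. If $k+2x'=-(k+2x)$, then $\iota_*\theta(x)=\theta(x')$. This is conjugation invariance of cobordism maps [OS3, Theorem 3.6]. It is used in the same way in [DM].

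**(F4)** The Manolescu–Ozsváth surgery complex [MO, Theorem 1.1] of the plumbing link computes $HF^-(Y,\mathfrak s)$. It has a finite filtration $\mathcal F_0\subset\dots\subset\mathcal F_n$ by the number of components of a sublink, with the following properties.

- (a) The $E^2$ page of the associated spectral sequence is $\bigoplus_{q,N}H_q(S_N)$. The summand $H_q(S_N)$ has filtration degree $q$ and Maslov degree $c-2N+q$ [OSS, Theorem 1.1 and §4].
- (b) The subcomplex $\mathcal F_0$ has one copy of $CF^-(S^3)$ for each spin$^c$ structure on the cobordism extending $\mathfrak s$. The inclusion of each copy induces the corresponding cobordism map [MO, Theorem 14.3, for the empty sublink].

These two sources complete with respect to $U$, which does not change any individual graded piece. To match (a) with [OSS, §3], identify their generator $U^i\otimes[k+2x,I]$ with the cube $(x,I)$ of $S_N$, where $N=i+\max_{J\subseteq I}\chi(x+b_J)$.

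**Proposition 4.1.** *Put $D=c-2m$. Then $HF^-_i(Y,\mathfrak s)=0$ for $i>D$, and $d(Y,\mathfrak s)=D$. For $x\in S_m\cap\Lambda$, the class $\theta(x)$ depends only on the component of $S_m$ containing $x$. The resulting map*
$$H_0(S_m)\longrightarrow HF^-_D(Y,\mathfrak s)$$
*is an isomorphism.*

*Proof.* By Theorem 3.1, a nonzero summand $H_q(S_{m+j})$ of $E^2$ has $0\le q\le j$. Its Maslov degree is therefore
$$D-2j+q\le D-j .$$
So $E^2$ vanishes in Maslov degrees above $D$, and hence so does $HF^-$. In degree $D$, the only summand is $H_0(S_m)$, which has filtration degree $0$.

No higher differential leaves this summand, because differentials lower the filtration degree. None enters it, because $E^2$ vanishes in Maslov degree $D+1$. Thus
$$\dim HF^-_D(Y,\mathfrak s)=\dim H_0(S_m),$$
and $HF^-_D(Y,\mathfrak s)$ lies in the image of $H_*(\mathcal F_0)$.

By (F4)(b), $HF^-_D(Y,\mathfrak s)$ is then spanned by the classes $U^i\theta(x)$ of degree $D$. By (F1), these have $i=0$ and $\chi(x)=m$. By (F2), $\theta$ is constant on the lattice points of each component of $S_m$. So the map in the statement is well defined and surjective. By the dimension count it is an isomorphism. Finally, $d=D$ because the classes $\theta(x)$ are not torsion. ∎

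The formula $d=D$ is not new. It is [N1, Theorem 8.3] for almost rational graphs, and Khan [Kh] deduced the general case from Zemke's isomorphism between lattice and Heegaard Floer homology [Z]. What we need is the vanishing above degree $D$ and the explicit basis in degree $D$.

## 5. Proofs of Theorem B and Corollary C

We recall the properties of the involutive correction terms that we use. They apply to rational homology spheres with spin structures.

**(I1)** $\underline d$ is the largest degree of a homogeneous non-torsion element of $HF^-$ fixed by $\iota_*$ [HMZ, Lemma 2.12].

**(I2)** We have $\underline d\le d\le\bar d$ and $\bar d\equiv d\pmod 2$. In our normalization, $\bar d$ is the degree of a nonzero element of the involutive homology $HFI^-$, and there are exact sequences $HF^-_i\to HFI^-_i\to HF^-_{i-1}$. All three correction terms vanish on the boundary of a spin rational homology ball [HM, §§4–5].

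**(I3)** The invariant $d$ is additive, and by [HMZ, Proposition 1.3],
$$\underline d(Y\#Y')\le\underline d(Y)+\bar d(Y'),\qquad \bar d(Y\#Y')\le\bar d(Y)+\bar d(Y').$$

*Proof of Theorem B.* Let $W$ be the Wu set of $\mathfrak s$, and apply §§3–4 with $k=w=b_W$. Since $\sigma=-n$, we have $c=-2\bar\mu$. Proposition 4.1 gives
$$d=-2\bar\mu-2m.\tag{2}$$

**Step 1: $\bar d=d$.** By Proposition 4.1, $HF^-$ vanishes above degree $d$. By (I2), $HFI^-_i=0$ for $i\ge d+2$, and so $\bar d=d$.

**Step 2: the central cube.** No two vertices of $W$ are adjacent. Otherwise the forest spanned by $W$ would have a vertex $v$ with exactly one neighbour in $W$. Then $w\cdot b_v=b_v^2+1$, contradicting that $w$ is characteristic.

It follows that $w\cdot b_J=b_J\cdot b_J$ for all $J\subseteq W$. In other words, $\chi$ vanishes at every vertex $-b_J$ of the cube
$$\square=(-w,W).$$
In particular $m\le0$.

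Let $\rho(x)=-x-w$. Since $w+2\rho(x)=-(w+2x)$, equation (1) and (F3) give
$$\chi\circ\rho=\chi,\qquad \iota_*\theta(x)=\theta(\rho(x)).\tag{3}$$
The map $\rho$ is the point reflection in $-w/2$, which is the barycentre of $\square$. It permutes the cubes. Distinct cubes have distinct barycentres, so $\square$ is the only cube that $\rho$ preserves.

**Step 3: $\underline d\ge-2\bar\mu$.** The points $0$ and $\rho(0)=-w$ are joined by edges of $\square$. By (F2) and (3), $\theta(0)$ is fixed by $\iota_*$. It is non-torsion of degree $-2\bar\mu$, so the inequality follows from (I1). In particular, if $d=-2\bar\mu$ then $\underline d=d$.

**Step 4: if $d\ne-2\bar\mu$, then $\underline d<d$.** By (2) we now have $m<0$, so $\square$ is not a cube of $S_m$. Hence $\rho$ acts freely on the set of cubes of $S_m$.

By Theorem 3.1, every component of $S_m$ has Euler characteristic $1$, so it consists of an odd number of cubes. Therefore $\rho$ preserves no component of $S_m$.

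By Proposition 4.1 and (3), $\iota_*$ thus permutes a basis of $HF^-_d(Y,\mathfrak s)$ without fixed points. So every $\iota_*$-invariant element of degree $d$ has the form $y+\iota_*y$.

On $U^{-1}HF^-(Y,\mathfrak s)\cong\mathbb F[U,U^{-1}]$, the degree-preserving automorphism $\iota_*$ is the identity. Hence $y+\iota_*y$ is $U$-torsion. By (I1), $\underline d<d$. ∎

*Proof of Corollary C.* Write $Y(\Gamma)=M_1\#\cdots\#M_r$, where the $M_i$ correspond to the components of $\Gamma$ and carry the induced spin structures. If $Y(\Gamma)$ bounds a spin rational homology ball, then $\underline d(Y(\Gamma))=0$ and $\sum_jd(M_j)=0$.

By (I3) and the equality $\bar d=d$ in Theorem B, for each $i$ we have
$$0=\underline d(Y(\Gamma))\le\underline d(M_i)+\sum_{j\ne i}d(M_j)=\underline d(M_i)-d(M_i)\le0 .$$
So $\underline d(M_i)=d(M_i)$, and Theorem B gives $\bar\mu(M_i)=-d(M_i)/2$. Summing over $i$ gives $\bar\mu(Y(\Gamma),\mathfrak s)=0$.

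Finally, a homology sphere $Y$ that is a singularity link is the boundary of a negative definite plumbing tree. If $\#^rY$ bounds a homology ball for some $r\ge1$, apply the first part to $r$ disjoint copies of that tree. This gives $r\bar\mu(Y)=0$. ∎
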